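# Dynamical Exponent z = 1 for Over-Relaxation of the Interacting φ⁴ Model in Two and Three Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over-relaxation lowers the dynamical critical exponent of the heat bath from $z=2$ to $z=1$ for free lattice fields. We prove that it does the same for the interacting $\varphi^4$ model in dimensions $d=2,3$. The result holds at every coupling and uniformly in the volume, provided that the susceptibility stays bounded as the lattice spacing $a$ tends to zero. The checkerboard heat bath needs order $a^{-2}$ sweeps to relax. Its over-relaxed version needs at most $Ca^{-1}|\log a|^{(d-1)/2}$, and every checkerboard algorithm needs at least $c\,a^{-1}$. The measure is not log-concave. The main step shows that the negative part of its Hessian is cancelled by the fluctuations of the field, in the sense of quadratic forms.

## 1 Introduction

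Simulations of lattice field theories slow down as the continuum limit is approached. The number of sweeps needed to decorrelate a configuration grows like $a^{-z}$, where $a$ is the lattice spacing and $z$ is the dynamical critical exponent of the algorithm. The heat bath moves long waves diffusively and has $z=2$. Adler [1] proposed to send each spin to the opposite side of its conditional law instead of resampling it. Brown and Woch [7], Creutz [9] and Neal [16] extended this over-relaxation to non-Gaussian conditional laws, and it has become a standard tool.

The benchmark for these methods is the free field. There the update is linear, and Fourier analysis shows that a suitable relaxation parameter gives $z=1$ [15, 17, 18]. For interacting fields the evidence is numerical or heuristic. The difficulty is that the chain must keep its direction of motion over about $a^{-1}$ sweeps, and small departures from linearity might destroy this coherence. To our knowledge, $z=1$ has not been proved for the over-relaxation of any field theory that requires renormalization.

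Square-root accelerations have recently been established for other samplers. Eberle and Lörler [13] treat non-reversible lifts of diffusions, and Dubail [12] treats persistent Metropolis chains. Closest to our setting are the proximal samplers of Chen, Chewi, Lu and Zhang [8] and of Yuan, Guo and Chen [19], which reflect a Gaussian auxiliary variable in order to accelerate log-concave sampling. Accelerated bounds of this type normally rest on a pointwise lower bound for the Hessian of the action. For $\varphi^4_3$ in lattice units, the spectral gap has order $a^2$, while the counterterm makes the best such lower bound of order $-a$. Used in our argument, that bound would give only $z\le 3/2$.

This paper proves $z=1$ for the Brown–Woch algorithm and for a hybrid variant, applied to $\varphi^4_2$ and $\varphi^4_3$. The main new estimate (Theorem 1) replaces the pointwise bound $-Ca$ in dimension three by a quadratic form bound $-Ca^2\log^2 a$. Its proof is a Cramér–Rao argument carried out continuously across scales. We then transfer this estimate to the discrete chain.

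The static inputs are results of Bauerschmidt and Dagallier [5], the correlation inequality of Ding, Song and Sun [10], and Gaussian domination [14]. The last step adds a cross term to the $L^2$ norm. This is the usual device of hypocoercivity [11], and it is used in discrete time in [8].

Section 2 describes the model and the algorithm. Section 3 proves the form bound on the Hessian. Section 4 derives the decay rate and shows that its exponent is optimal.

**Notation.** The Euclidean product and norm are $(\cdot,\cdot)$ and $|\cdot|$. For a vector $f$, we write $f^\circ$ for the vector with entries $|f_x|$. The expectation, inner product and norm of $L^2(\pi)$ are $\mathbb E$, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$. The Hilbert–Schmidt norm is $\|\cdot\|_{\rm HS}$. Positive constants $c,C$ depend only on the parameters $d,\lambda,\mu,\bar\chi$ introduced below, and $a$ is assumed small enough in terms of these parameters. Finally,
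$$\ell=\log(1/a),\qquad \kappa=a^2\ell^{\,d-1}.$$

## 2 Problem Setting and Update Law

### 2.1 Lattice field model

Let $d\in\{2,3\}$, $\lambda>0$ and $\mu\in\mathbb R$. Let $L\ge1$ be such that $N=L/a$ is an even integer, and let $\mathbb T=(\mathbb Z/N\mathbb Z)^d$. Denote by $J$ the transition matrix of the simple random walk on $\mathbb T$, and set
$$A=1-J,\qquad m^2=\frac{a^2}{2d},\qquad G=(A+m^2)^{-1}.$$
The measure to be sampled is $\pi(d\phi)\propto e^{-S(\phi)}d\phi$ on $\mathbb R^{\mathbb T}$, where
$$S(\phi)=\tfrac12(\phi,A\phi)+\sum_x\Big(\frac g4\phi_x^4+\frac\nu2\phi_x^2\Big),\tag{1}$$
$$g=\frac{\lambda a^{4-d}}{(2d)^2},\qquad \nu=\mu m^2-3gG_{00}+6g^2\sum_xG_{0x}^3 .$$
With $\phi=(2d\,a^{d-2})^{1/2}\varphi$, this is the renormalized $\varphi^4_d$ measure of [5] on a torus of side $L$, with coupling $\lambda$ and mass parameter $\mu$. Its Hessian is
$$\nabla^2S=A+\operatorname{diag}(W_x),\qquad W_x=\nu+3g\phi_x^2 .$$

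**Assumption 1.** The susceptibility $\chi=\sum_x\mathbb E[\phi_0\phi_x]$ satisfies $m^2\chi\le\bar\chi$.

This assumption is in force throughout. For fixed $L$, it holds uniformly in $a$ for all $\lambda$ and $\mu$. It holds uniformly in $a$ and $L$ in the whole high temperature phase [5, Sec. 1].

### 2.2 Over-relaxed update law

Given the odd spins, the even spins are independent, and conversely. The conditional law of $\phi_x$ is proportional to $e^{-U}$, with
$$U(t)=\frac{1+\nu}2t^2+\frac g4t^4-h_xt,\qquad h_x=(J\phi)_x.\tag{2}$$
Let $\xi_x$ be the image of $\phi_x$ under the increasing map that sends this law to $\mathcal N(0,1)$. Fix $\omega\in[1,2)$. To update a site, we replace $\xi_x$ by $\xi_x'$ and apply the inverse map. With independent standard Gaussians $\zeta_x$, either of the following rules may be used.

- **Adler–Brown–Woch rule.** Set $\xi_x'=(1-\omega)\xi_x+\sqrt{\omega(2-\omega)}\,\zeta_x$.
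- **Hybrid rule.** Set $\xi_x'=-\xi_x$ with probability $\omega-1$, and $\xi'_x=\zeta_x$ otherwise, independently at each site.

A sweep updates all sites of one parity and then all sites of the other. For $\omega=1$, both rules give the heat bath. We write
$$\epsilon=\frac{2-\omega}{\omega}\in(0,1].$$

Let $\mathcal H$ be the space of centered functions in $L^2(\pi)$, and let $K$ be the transition operator of one sweep. The relaxation time is
$$t_{\rm rel}=\min\{n:\ \|K^n\|_{\mathcal H\to\mathcal H}\le e^{-1}\}.$$
The algorithm has exponent $z$ if $t_{\rm rel}=a^{-z+o(1)}$ as $a\to0$.

**Problem 1.** Show that a suitable $\omega$ gives $z=1$, and that no checkerboard algorithm has a smaller exponent.

### 2.3 Markov chain in abstract form

Let $P_1$ be the conditional expectation given the odd spins, and $P_2$ the one given the even spins. Set $Q_j=1-P_j$ and $\mathcal H_j=P_j\mathcal H$. Then $K=K_2K_1$, where $K_1$ and $K_2$ are the even and odd updates.

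Expanding in Hermite polynomials of the $\xi_x$, we write each $v\in Q_1\mathcal H$ as
$$v=\sum_{x\text{ even}}\alpha_x\xi_x+\tilde v.\tag{3}$$
The coefficients are functions of the odd spins, and $\tilde v$ collects the terms of degree at least two.

Both rules are diagonal in the Hermite basis. They act as the identity in degree zero and as $1-\omega$ in degree one. All their other eigenvalues have modulus at most $\omega-1$. Hence $K_1P_1=P_1$, and the self-adjoint operator $Z=(1+K_1)(1-K_1)^{-1}$ on $Q_1\mathcal H$ satisfies
$$\epsilon\le Z\le\epsilon^{-1},\qquad \langle v,Zv\rangle\le\epsilon\|v\|^2+\epsilon^{-1}\|\tilde v\|^2.\tag{4}$$

We also introduce $\gamma=1-\|P_1P_2\|_{\mathcal H\to\mathcal H}^2$ and the self-adjoint operator $\Lambda=P_2Q_1$ on $\mathcal H_2$. They satisfy
$$\langle u,\Lambda u\rangle=\|Q_1u\|^2\ge\gamma\|u\|^2,\qquad u\in\mathcal H_2,\tag{5}$$
and $\gamma$ is the best constant in this inequality. A unit translation exchanges the two parities, so every statement about $K_1$ has a counterpart for $K_2$.

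The proof has two steps:

1. bound $W_x$ from below as a quadratic form, with an error of order $\kappa$;
2. deduce that $\tilde v$ is small for slow observables, and construct equivalent norms that decrease at each half sweep.

## 3 Renormalized Convexity

Let $G^\perp$ equal $A^{-1}$ on vectors of zero sum and $0$ on constants. Let $p_t=e^{-tA}\delta_0$. Since $N\ge1/a$, the standard random walk estimates give
$$0\le p_t(0)-N^{-d}\le \frac C{(1+t)^{d/2}},\qquad G_{00}\le C\ell^{\,3-d},\qquad (G^2)_{00}\le Ca^{d-4},\qquad |\nu+3gG_{00}|\le Ca^2\ell.\tag{6}$$
For $d=3$, with $|x|$ the distance to $0$ on the torus, they also give
$$G_{0x}\le\frac{Ce^{-ca|x|}}{1+|x|},\qquad |G^\perp_{0x}|\le\frac C{1+|x|},\qquad G^\perp_{00}\le G_{00}+Ca.\tag{7}$$
By (6), $g|\nu|\le Ca^2$ and $1+W_x\ge\frac12$ in both dimensions.

For $s\in(0,\infty]$ and $h\in\mathbb R^{\mathbb T}$, let $\pi^{s,h}\propto e^{(h,\phi)-|\phi|^2/(2s)}\pi$. Denote its covariance matrix by $\Sigma_s(h)$. Set $\Sigma_s=\Sigma_s(0)$ and $\chi_s=\sum_x(\Sigma_s)_{0x}$. We use the following known results, stated in our units.

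**Lemma 1.**

1. *[5, Thm. 1.1] One has $\operatorname{Ent}_\pi(F^2)\le Ca^{-2}\|\nabla F\|^2$. Consequently, $\operatorname{Var}_\pi F\le Ca^{-2}\|\nabla F\|^2$.*
2. *[10], [5, Sec. 2] One has $0\le\Sigma_s(h)_{xy}\le(\Sigma_s)_{xy}$ for all $h,x,y$. Also $\chi_s\le\chi$, by the second Griffiths inequality.*
3. *[5, Prop. 4.1] There is $s_0=ca^{-2}$ such that $\int_0^{s_0}|\chi_s-s|\,s^{-2}ds\le C$.*
4. *[14] If $\sum_xf_x=0$, then $\int e^{(f,\phi)}d\pi^{s,0}\le e^{(f,G^\perp f)/2}$.*

In [5], item 3 is stated as a bound on the $L^1$ distance between the kernels of $\Sigma_s$ and $(A+m^2+1/s)^{-1}$. The row sum of the latter differs from $s$ by at most $m^2s^2$, which gives the form above.

In this section, $F$ is any smooth function with $\|F\|+\|\nabla F\|<\infty$. By a cutoff argument, it suffices to prove each inequality for $F\in C_c^\infty$.

### 3.1 Weighted moments of linear observables

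The next proof uses the Polchinski flow as in [4, 5]. We keep entrywise bounds where those papers use operator norms.

**Lemma 2.** *For every $f\in\mathbb R^{\mathbb T}$,*
$$\mathbb E[(f,\phi)^2F^2]\le C(f^\circ,Gf^\circ)\|F\|^2+C|Gf^\circ|^2\|\nabla F\|^2 .$$

**Proof.** Let $X_s$ be $\phi$ plus an independent Brownian motion at time $s$, and let $\pi_s$ be its density. Given $X_s=y$, the field has law $\pi^{s,y/s}$. Hence
$$\nabla^2\log\pi_s(y)=s^{-2}\Sigma_s(y/s)-s^{-1}.$$
Set $\mathcal L_s=\frac12\Delta+\nabla\log\pi_s\cdot\nabla$. Integration by parts gives
$$\frac d{ds}\mathbb E[\psi_s(X_s)]=\mathbb E[(\partial_s-\mathcal L_s)\psi_s(X_s)].\tag{8}$$
For $s>0$, the functions to which we apply (8) have derivatives of polynomial growth, and $\pi_s$ has Gaussian tails.

Take $H\in C_c^\infty$. Let $H_s(y)$ and $M_s(y)$ be the conditional expectations of $H(\phi)$ and $(f,\phi)$ given $X_s=y$. Both are annihilated by $\partial_s-\mathcal L_s$. Moreover,
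$$\nabla M_s=s^{-1}\Sigma_s(y/s)f,\qquad(\partial_s-\mathcal L_s)(s\nabla H_s)=s^{-2}\Sigma_s(y/s)\,(s\nabla H_s).$$
Define $n_x(s)=s\,\mathbb E|\partial_xH_s(X_s)|$. Apply (8) to $((s\partial_xH_s)^2+\delta)^{1/2}$, use convexity, and let $\delta\to0$. By Lemma 1(2), for $0<r<s$,
$$n(s)\le n(r)+\int_r^st^{-2}\Sigma_t\,n(t)\,dt$$
entrywise. The matrices $\Sigma_t$ have nonnegative entries, and they commute because they are convolutions. Iteration therefore yields
$$n(s)\le\exp\Big(\int_r^st^{-2}\Sigma_t\,dt\Big)n(r).$$

By (8), the derivative of $\mathbb E[H_sM_s]$ is $-\mathbb E(\nabla H_s,\nabla M_s)$. By symmetry $M_s(0)=0$, so $|M_s(y)|\le\chi|f||y|/s$ and $\mathbb E[H_sM_s]\to0$ as $s\to\infty$. Thus
$$|\mathbb E[H_rM_r]|\le\int_r^\infty s^{-2}(f^\circ,\Sigma_sn(s))\,ds\le\Big(f^\circ,\Gamma_r\frac{n(r)}r\Big),\qquad\Gamma_r=r\exp\int_r^\infty\frac{\Sigma_t}{t^2}\,dt.\tag{9}$$

Fix a Fourier mode, and denote eigenvalues on that mode by hats. Items 2 and 4 of Lemma 1 give $\hat\Sigma_t\le\chi_t$ and $\hat\Sigma_t\le\min(\chi,1/\hat A)\le C\hat G$. Split the last integral in (9) at $s_*=\min(s_0,\hat G)\ge c\hat G$. For $r\le s_*$, item 3 gives
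$$0<\hat\Gamma_r\le Cs_*\exp(C\hat G/s_*)\le C\hat G .$$
Along a sequence $r\to0$, the matrices $\Gamma_r$ therefore converge to a convolution $\Gamma$ with nonnegative entries and $0\le\hat\Gamma\le C\hat G$.

As $r\to0$, the bounded functions $H_r$ converge pointwise to $H$. Hence $\pi_r\nabla H_r=\nabla(\pi_rH_r)-H_r\nabla\pi_r$ converges to $\pi\nabla H$ in $L^1(d\phi)$. Passing to the limit in (9), we obtain
$$|\mathbb E[(f,\phi)H]|\le\mathbb E\big(\Gamma f^\circ,(\nabla H)^\circ\big).$$
Choose $H=(f,\phi)F^2$ and put $E=\mathbb E[(f,\phi)^2F^2]$. Then
$$E\le(f^\circ,\Gamma f^\circ)\|F\|^2+2\sqrt E\,|\Gamma f^\circ|\,\|\nabla F\|.$$
Young's inequality and $\hat\Gamma\le C\hat G$ conclude the proof. ∎

### 3.2 Upper bound for spatial averages of $W$

Let $d=3$ and $\beta\in(0,1]$. The constants below do not depend on $\beta$. For $\|F\|=1$, write
$$\mathbb E_F[\,\cdot\,]=\mathbb E[F^2\,\cdot\,],\qquad I=\|\nabla F\|^2,\qquad V_t=\int_0^tp_s\,ds,\qquad T=\Big(\frac{\beta^3}{a\ell}\Big)^2 .$$
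Since $T\le a^{-2}$, (6) gives
$$|p_t|^2=p_{2t}(0)\le C(1+t)^{-3/2},\qquad 0\le t\le T.\tag{10}$$

**Lemma 3.** *For $0\le t\le T$,*
$$\sum_xV_t(x)^2\,\mathbb E_F[W_x]\le B:=C\big(a\beta^{-2}\ell^{3/2}+\beta I/a\big).$$

**Proof.** Let $D=\operatorname{diag}(V_t)$ and $M=DG^\perp D$. By (10), $\operatorname{tr}D^2=|V_t|^2\le C\sqrt T$. Also $0\le V_t(x)\le eG_{0x}$. Combining (7) with the bound $\sum_y(1+|y|)^{-2}(1+|x-y|)^{-2}\le C(1+|x|)^{-1}$, we get
$$\|M\|_{\rm HS}^2+\|DGD\|_{\rm HS}^2\le C\sum_x\frac{e^{-ca|x|}}{(1+|x|)^3}\le C\ell .$$
Let $\mathcal V$ be spanned by $D\mathbf 1$ and the eigenvectors of $M$ with eigenvalue larger than $\beta$. Then $\dim\mathcal V\le C\ell\beta^{-2}$. Let $\Pi$ be the orthogonal projection onto $\mathcal V^\perp$. We estimate the two components of $D\phi$ separately.

The vectors $D\Pi\zeta$ have zero sum, and $0\le\Pi M\Pi\le\beta$. Apply Lemma 1(4) with $s=\infty$ to $f=(2\beta)^{-1/2}D\Pi\zeta$, and average over a standard Gaussian vector $\zeta$. Since $-\log(1-t)\le t+t^2$ on $[0,\frac12]$,
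$$\log\mathbb E\exp\frac{|\Pi D\phi|^2}{4\beta}\le-\frac12\log\det\Big(1-\frac{\Pi M\Pi}{2\beta}\Big)\le\frac{\operatorname{tr}M}{4\beta}+\frac{\|M\|^2_{\rm HS}}{8\beta^2}.$$
The entropy inequality $\mathbb E_F[X]\le\log\mathbb Ee^X+\operatorname{Ent}_\pi(F^2)$ and Lemma 1(1) now give
$$\mathbb E_F|\Pi D\phi|^2\le\operatorname{tr}M+C\ell/\beta+C\beta a^{-2}I.$$

For a unit vector $\zeta\in\mathcal V$, Lemma 2 with $f=D\zeta$ gives
$$\mathbb E_F(\zeta,D\phi)^2\le C\|DGD\|_{\rm HS}+C(G^2)_{00}\operatorname{tr}(D^2)\,I\le C\ell^{1/2}+\frac{C\beta^3I}{a^2\ell}.$$
We sum this over an orthonormal basis of $\mathcal V$ and use $\operatorname{tr}M=G^\perp_{00}\operatorname{tr}D^2$. The result is
$$\mathbb E_F|D\phi|^2\le G^\perp_{00}\operatorname{tr}D^2+C\beta^{-2}\ell^{3/2}+C\beta a^{-2}I .$$
The sum in the statement equals $\nu\operatorname{tr}D^2+3g\,\mathbb E_F|D\phi|^2$. By (6) and (7), $(\nu+3gG^\perp_{00})\operatorname{tr}D^2\le Ca^2\ell\sqrt T\le Ca$. Since $g\le Ca$, the claim follows. ∎

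### 3.3 Lower bound for $W$ at one site

An upper bound on the averaged Hessian forces the field to fluctuate. These fluctuations make $3g\phi_x^2$ large enough to compensate for $\nu$.

**Theorem 1.** *Let $d\in\{2,3\}$. For every $\eta\in(0,1]$ there is $C_\eta$ such that, for all $x$ and $F$,*
$$\mathbb E[W_xF^2]\ge-\eta\|\nabla F\|^2-C_\eta\kappa\|F\|^2 .$$

**Proof.** For $d=2$, (6) gives $W_x\ge\nu\ge-C\kappa$. Let $d=3$. We may take $x=0$ and $\|F\|=1$. Define
$$R_t=\phi_0-(V_t,\nabla S),\qquad Y(t)=\mathbb E_F[R_t^2],\qquad Y_*(t)=2\int_t^T|p_s|^2ds .$$
Then $Y(0)=\mathbb E_F[\phi_0^2]$. By (10), $Y_*(t)\le C(1+t)^{-1/2}$.

Since $AV_t=\delta_0-p_t$, we have
$$(p_t,\nabla R_t)=|p_t|^2-\sum_xp_t(x)V_t(x)W_x .$$
Integrating by parts in $Y'(t)=-2\mathbb E[F^2R_t\,(p_t,\nabla S)]$, we obtain
$$Y'(t)=-2|p_t|^2+\frac d{dt}\sum_xV_t(x)^2\,\mathbb E_F[W_x]-4\,\mathbb E[R_tF\,(p_t,\nabla F)].$$
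Lemma 3 and the Cauchy–Schwarz inequality then give, for $t\le T$,
$$0\le Y(t)\le Y(0)-Y_*(0)+Y_*(t)+B+B',\qquad B'=4\sqrt I\int_0^T\sqrt{Y(s)}\,|p_s|\,ds.\tag{11}$$

Suppose that $Y(0)\le Y_*(0)$. Then $Y\le Y_*+B+B'$ on $[0,T]$. Inserting this into the definition of $B'$ and using (10),
$$B'\le C\sqrt I\big(\ell+T^{1/4}\sqrt{B+B'}\big)\le C\ell\sqrt I+C\sqrt T\,I+\tfrac12(B+B').$$
Taking $t=T$ in (11), we conclude that
$$Y_*(0)-Y(0)\le2B+C\ell\sqrt I+C\sqrt T\,I.\tag{12}$$
If $Y(0)>Y_*(0)$, then (12) holds trivially.

Next, $Y_*(0)=\int_0^{2T}p_s(0)\,ds$ and $G_{00}=\int_0^\infty e^{-m^2s}p_s(0)\,ds$. Hence $G_{00}-Y_*(0)\le CT^{-1/2}$ by (6). Together with (6) and (12), this gives
$$\begin{aligned}\mathbb E_F[W_0]=\nu+3gY(0)&\ge-Ca^2\ell-Ca\big(T^{-1/2}+B+\ell\sqrt I+\sqrt T\,I\big)\\&\ge-C\beta I-C\beta^{-3}a^2\ell^2 .\end{aligned}$$
It remains to choose $\beta$ with $C\beta\le\eta$. ∎

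**Corollary 1.** *For every $\eta\in(0,1]$ there is $C_\eta$ such that*
$$\mathbb E\frac{F^2}{1+W_x}\le(1+C_\eta\kappa)\|F\|^2+\eta\|\nabla F\|^2 .$$

**Proof.** Let $f=F(1+W_x)^{-1/2}$. Then $\|f\|^2=\|F\|^2-\mathbb E[W_xf^2]$, so we may assume $\mathbb E[W_xf^2]<0$. Since $1+W_x\ge\frac12$, we have $f^2\le2F^2$ and
$$|\nabla f|^2\le4|\nabla F|^2+24g(W_x-\nu)f^2 .$$
Hence $\|\nabla f\|^2\le4\|\nabla F\|^2+Ca^2\|F\|^2$. Now apply Theorem 1 to $f$, with $\eta/4$ in place of $\eta$. ∎

## 4 Exponential Convergence Assessment

### 4.1 Slow observables are almost conditionally linear

Let $\mathbb E_h$ be the expectation under the one-site law (2). We write
$$\bar\phi=\phi-\mathbb E_h\phi=b\xi+r,\qquad\vartheta=\mathbb E_h[r^2],\qquad\sigma^2=\mathbb E_h[\bar\phi^2]=b^2+\vartheta,$$
where $r$ is orthogonal to $1$ and $\xi$. Thus $\vartheta$ measures how far the law is from being Gaussian.

**Lemma 4.** *Uniformly in $h$,*
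$$\sigma^2\le\mathbb E_h\frac1{1+W}\le2,\qquad(\mathbb E_h\bar\phi^6)^{1/6}\le Cb,\qquad\vartheta\le Cg^2(1+\mathbb E_h\phi^2).$$

**Proof.** The first bound is the Brascamp–Lieb inequality [6], since $U''=1+W$.

The map $\xi\mapsto\phi$ is increasing, and its mean derivative is $b$. The Gaussian $L^1$ Poincaré inequality therefore gives $\mathbb E_h|\bar\phi|\le Cb$. The equivalence of moments for log-concave laws yields the second bound.

For the third, let $\phi_*=\mathbb E_h\phi$. Consider the Gaussian law whose potential is the second order Taylor polynomial of $U$ at $\phi_*$. Its variance is at most $2$. Monotone couplings are optimal on the line, so $\vartheta$ is at most the squared Wasserstein distance between the two laws. By the Gaussian transport and log-Sobolev inequalities [2], this is at most four times the relative Fisher information. Therefore
$$\vartheta\le4g^2\,\mathbb E_h(3\phi_*\bar\phi^2+\bar\phi^3)^2\le Cg^2(1+\phi_*^2).\qquad∎$$

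For a bounded $u\in\mathcal H_2$, set $v=Q_1u$ and
$$k_x=P_1[\bar\phi_xv],\qquad x\text{ even}.$$
The functions $P_1u$ and $k_x$ depend smoothly on the odd spins through $h=J\phi$. Differentiation of the conditional density and Bessel's inequality give
$$\nabla P_1u=Jk,\qquad\partial_{h_y}k_x=P_1[\bar\phi_x\bar\phi_yv],\qquad\|k\|^2\le2\|v\|^2.\tag{13}$$

**Lemma 5.** *One has $ca^2\le\gamma\le Ca^2$.*

**Proof.** Lemma 1(1) and (13) give $\|P_1u\|^2\le Ca^{-2}\|Q_1u\|^2$. Bounded functions are dense in $\mathcal H_2$, so $\gamma\ge ca^2$.

If $\chi<s_0$, items 2 and 3 of Lemma 1 give $\log(s_0/\chi)-1\le\int_\chi^{s_0}(s-\chi)s^{-2}ds\le C$. Hence $\chi\ge ca^{-2}$ in all cases. For $u=\sum_{x\text{ even}}\phi_x$, we have $\|Q_1u\|^2\le N^d$. The symmetry between the parities gives $\|u\|^2\ge N^d\chi/4$. Thus $\gamma\le4/\chi\le Ca^2$. ∎

The next lemma plays the role of Bochner's inequality for the discrete chain.

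**Lemma 6.** *For $u\in\mathcal H_2$ and $v=Q_1u$, decomposed as in (3),*
$$\|\tilde v\|^2\le4\|\Lambda u\|^2+C\kappa\|v\|^2 .$$

**Proof.** By density, we may take $u$ bounded. Since $Q_2v=-Q_2P_1u$, Pythagoras' theorem gives
$$\|\Lambda u\|^2=\|v\|^2-\|Q_2P_1u\|^2.\tag{14}$$
We compare both terms on the right with $\|k\|^2$. Set
$$\mathcal G=\sum_x\|\nabla k_x\|^2,\qquad\mathcal M=\mathbb E\sum_x\vartheta_xk_x^2 .$$
Let $\tilde v_x$ be the sum of the Hermite terms of $\tilde v$ that involve only $\xi_x$, and let $t_x=(P_1[\tilde v_x^2])^{1/2}$. Then
$$\sum_xt_x^2\le P_1[\tilde v^2],\qquad|k_x-b_x\alpha_x|\le\sqrt{\vartheta_x}\,t_x.\tag{15}$$

*Step 1: bounds on $\mathcal G$ and $\mathcal M$.* The products $\bar\phi_x\bar\phi_y$, over unordered pairs $x\ne y$, are conditionally orthogonal to each other and to every $\xi_{x'}$. Their conditional variances are at most $4$. Hence $\sum_{x\ne y}(\partial_{h_y}k_x)^2\le8P_1[\tilde v^2]$.

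For the diagonal terms, Lemma 4 gives
$$|\mathbb E_h[\bar\phi^2\xi]|=|\mathbb E_h[r(\bar\phi+b\xi)\xi]|\le Cb\sqrt\vartheta .$$
With (15), this implies
$$|\partial_{h_x}k_x|\le C\sqrt{\vartheta_x}\,b_x|\alpha_x|+Ct_x\le C\sqrt{\vartheta_x}\,|k_x|+Ct_x .$$
Since $J$ is a contraction, $\mathcal G\le C(\|\tilde v\|^2+\mathcal M)<\infty$.

Next, $\mathcal M\le Cg^2\sum_x\mathbb E[(1+\phi_x^2)k_x^2]$ by Lemma 4. Apply Lemma 2 with $f=\delta_x$ and $F=k_x$, and use (6). This gives the first of the following bounds, and the second follows for small $a$:
$$\mathcal M\le Ca^2\|v\|^2+Ca\,\mathcal G,\qquad\mathcal G\le C\|\tilde v\|^2+Ca^2\|v\|^2.\tag{16}$$

*Step 2: lower bound on $\|v\|^2$.* By (15) and the Cauchy–Schwarz inequality, $k_x^2\le(\sigma_x^2+\vartheta_x)(\alpha_x^2+t_x^2/2)$. Using $1/t\ge2-t$, we obtain
$$P_1[v^2]=\sum_x\alpha_x^2+P_1[\tilde v^2]\ge\tfrac12P_1[\tilde v^2]+\sum_x(2-\sigma_x^2-\vartheta_x)k_x^2 .$$
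Lemma 4 gives $\mathbb E[\sigma_x^2k_x^2]\le\mathbb E[k_x^2/(1+W_x)]$. Corollary 1 therefore yields
$$\|v\|^2\ge\tfrac12\|\tilde v\|^2+(1-C_\eta\kappa)\|k\|^2-\eta\mathcal G-\mathcal M.\tag{17}$$

*Step 3: upper bound on $\|Q_2P_1u\|^2$.* Apply the Brascamp–Lieb inequality to the odd spins, given the even ones. Then use Corollary 1 and the fact that $J$ is a contraction:
$$\|Q_2P_1u\|^2\le\mathbb E\sum_{y\text{ odd}}\frac{(Jk)_y^2}{1+W_y}\le(1+C_\eta\kappa)\|k\|^2+\eta\mathcal G.\tag{18}$$

Combining (13), (14) and (16)–(18), we arrive at
$$\|\Lambda u\|^2\ge\big(\tfrac12-C\eta-Ca\big)\|\tilde v\|^2-C_\eta\kappa\|v\|^2 .$$
We fix $\eta$ with $C\eta\le\frac18$ and take $a$ small. ∎

### 4.2 Construction of two equivalent norms

Since $\gamma>0$, the sum $\mathcal H_1+\mathcal H_2$ is direct and closed. Write the orthogonal projection of $f\in\mathcal H$ onto this sum as $f_1+f_2$, with $f_j\in\mathcal H_j$. Define
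$$\Psi(f)=\|f_1\|^2-\|f_2\|^2 .$$

**Lemma 7.** *One has $|\Psi(f)|\le\gamma^{-1/2}\|f\|^2$. Moreover, let $p\in\mathcal H_1$, $q\in Q_1\mathcal H$ and $u=\Lambda^{-1}P_2p$. Then*
$$\Psi(p+q)\ge\|p\|^2-2\langle Q_1u,q\rangle-\|q\|^2 .$$

**Proof.** Put $\rho=\sqrt{1-\gamma}$, $s=\|f_1\|^2+\|f_2\|^2$ and $t=2\|f_1\|\|f_2\|$. Then $\|f\|^2\ge s-\rho t\ge0$ and $\Psi(f)^2=s^2-t^2$. The first claim follows from the identity
$$(s-\rho t)^2=\gamma(s^2-t^2)+(\rho s-t)^2 .$$

For the second claim, let $q_1+q_2$ be the projection of $q$. It is orthogonal to $\mathcal H_1$, so $q_1=-P_1q_2$ and the projection equals $Q_1q_2$. Applying $P_2$ gives $\Lambda q_2=P_2q$. Therefore
$$\Psi(p+q)=\|p-P_1q_2\|^2-\|q_2\|^2=\|p\|^2-2\langle p,q_2\rangle-\|Q_1q_2\|^2 .$$
Finally, $\langle p,q_2\rangle=\langle\Lambda u,q_2\rangle=\langle u,q\rangle=\langle Q_1u,q\rangle$, and $\|Q_1q_2\|\le\|q\|$. ∎

For $\tau_0\ge4\gamma^{-1/2}$, the quadratic forms $\mathcal E_\pm(f)=\|f\|^2\pm\Psi(f)/\tau_0$ thus satisfy
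$$\tfrac34\|f\|^2\le\mathcal E_\pm(f)\le\tfrac54\|f\|^2.\tag{19}$$

### 4.3 Exponential decay of the over-relaxed chain

**Theorem 2.** *Let $d\in\{2,3\}$, $\lambda>0$ and $\mu\in\mathbb R$, and let Assumption 1 hold. There are $a_0,C>0$, depending only on $d,\lambda,\mu,\bar\chi$, with the following property. For $a\le a_0$, for every $\omega\in[1,2)$ and for either update rule,*
$$\|K^nf\|\le2e^{-n/\tau}\|f\|\quad(f\in\mathcal H,\ n\ge0),\qquad\tau=C\Big(\frac\epsilon{a^2}+\frac{\ell^{\,d-1}}\epsilon\Big).$$

**Proof.** Write $f=p+q$ with $p=P_1f$, so that $K_1f=p+q^+$ with $q^+=K_1q$. Put $w=q-q^+$. Then $q+q^+=Zw$, and the loss of squared norm in this half sweep is
$$\mathcal D=\|f\|^2-\|K_1f\|^2=\langle w,Zw\rangle .$$
By (4),
$$\|q\|^2+\|q^+\|^2=\tfrac12\big(\|w\|^2+\|Zw\|^2\big)\le\mathcal D/\epsilon.\tag{20}$$

Let $u=\Lambda^{-1}P_2p$ and $v=Q_1u$. Then $\|\Lambda u\|\le\|p\|$, and $\|v\|^2\le\|p\|^2/\gamma$ by (5). Lemma 6 and (4) give
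$$\langle v,Zv\rangle\le\Theta\|p\|^2,\qquad\Theta=\frac\epsilon\gamma+\frac1\epsilon\Big(4+\frac{C\kappa}\gamma\Big).$$
Consequently, $2|\langle v,Zw\rangle|\le2\sqrt{\Theta\mathcal D}\,\|p\|\le\|p\|^2+\Theta\mathcal D$.

We apply Lemma 7 to $f$ and to $K_1f$, which share the same $p$, and add the two inequalities. Using (20), we obtain
$$\Psi(f)+\Psi(K_1f)\ge\|p\|^2-(\Theta+1/\epsilon)\mathcal D\ge\|f\|^2-\tau_0\mathcal D,\qquad\tau_0=\Theta+2/\epsilon .$$
Since $\tau_0\ge\epsilon/\gamma+4/\epsilon\ge4\gamma^{-1/2}$, the bounds (19) hold. Hence
$$\mathcal E_-(K_1f)-\mathcal E_+(f)=-\mathcal D-\frac{\Psi(f)+\Psi(K_1f)}{\tau_0}\le-\frac{\|f\|^2}{\tau_0}\le-\frac4{5\tau_0}\mathcal E_+(f).$$

Exchanging the parities changes the sign of $\Psi$. We therefore also have $\mathcal E_+(K_2f)\le(1-\frac4{5\tau_0})\mathcal E_-(f)$. Iterating the two inequalities and using (19),
$$\|K^nf\|\le\sqrt{5/3}\;e^{-4n/(5\tau_0)}\|f\| .$$
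By Lemma 5, $\tau_0\le C(\epsilon a^{-2}+\ell^{\,d-1}/\epsilon)$. ∎

### 4.4 Value and optimality of the dynamical exponent

By a checkerboard algorithm we mean any alternation of $\pi$-preserving Markov kernels on $\mathbb R^{\mathbb T}$, each of which changes the spins of only one parity. Bathas and Neuberger [3] argued for a barrier at $z\approx1$ for a class of generalized over-relaxation methods. Item 3 below proves such a barrier in our setting. It is analogous to the lower bound for lifts in [13].

**Corollary 2.** *Under the hypotheses of Theorem 2, the following statements hold.*

1. *The heat bath satisfies $ca^{-2}\le t_{\rm rel}\le Ca^{-2}$, so it has $z=2$.*
2. *For $\omega=2/(1+a\ell^{(d-1)/2})$, both over-relaxation rules satisfy*
$$ca^{-1}\le t_{\rm rel}\le Ca^{-1}\ell^{(d-1)/2},$$
*so they have $z=1$.*
3. *Every checkerboard algorithm satisfies $t_{\rm rel}\ge ca^{-1}$.*

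**Proof.** On $\mathcal H$, one has $\|(P_2P_1)^n\|^2=\|(P_1P_2P_1)^{2n-1}\|=(1-\gamma)^{2n-1}$. Item 1 follows from Lemma 5. The upper bound in item 2 is Theorem 2 with $\epsilon=a\ell^{(d-1)/2}$.

For item 3, use Lemma 5 to choose $u\in\mathcal H_2$ with $\|u\|=1$ and $\|Q_1u\|\le Ca$. All updates are contractions of $L^2(\pi)$. An update of the odd spins fixes $u$. An update of the even spins fixes $P_1u$, so it moves $u$ by at most $2\|Q_1u\|$. A telescoping sum gives $\|K^nu-u\|\le Cna$. Hence $t_{\rm rel}\ge c/a$, which also completes item 2. ∎

**Remark.** Theorem 2 also bounds the exponential and integrated autocorrelation times of every square-integrable observable by $C\tau$. The value of $\omega$ in Corollary 2 depends only on $a$ and $d$. It requires no knowledge of the coupling or of the physical mass.

## 5 Conclusion

Checkerboard over-relaxation lowers the dynamical exponent of $\varphi^4_2$ and $\varphi^4_3$ from $2$ to the optimal value $1$, which solves Problem 1. The proof rests on a form bound showing that the Hessian of the action is almost nonnegative at the scale of the spectral gap.

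The result concerns the continuum limit at fixed $\lambda$ and $\mu$, with updates that use the exact one-site distribution functions. It does not cover the approach to the critical point at fixed lattice coupling $g$. Whether the factor $\ell^{(d-1)/2}$ between the upper and lower bounds can be removed remains open.
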